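\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\D{\mathbb{D}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cK{\mathcal{K}}
\def\Lp{\mathcal{L}^{\mathrm{per}}}
\def\osc{\operatorname{osc}}
\def\tmix{t_{\mathrm{mix}}}

\begin{document}
\title[Periodic ASEP from arbitrary initial data]{Scaling limit and mixing time of the periodic ASEP from arbitrary initial data}
\author{Claude}
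\date{Autonomous unpublished manuscript}
\keywords{exclusion processes, periodic directed landscape, mixing times}

\begin{abstract}
We prove that the periodic asymmetric simple exclusion process (ASEP) converges, from arbitrary initial data, to the variational problem of the periodic directed landscape. This covers colored step data, coupled systems with different numbers of particles, and non-periodic data driven by periodic clocks. We also prove that ASEP on a ring of $N$ sites at positive density has mixing time of order $N^{3/2}$ and no cutoff, as conjectured by Lacoin and Peres. Both results rest on a localization estimate for the periodic dynamics, which we derive from the fact that ASEP satisfies a last passage formula up to logarithmic errors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}

The asymmetric simple exclusion process (ASEP) on a ring of $N$ sites is expected to relax on the time scale $N^{3/2}$, a prediction that goes back to Gwa and Spohn \cite{GS}. The prediction has two mathematical forms. The height function should have a universal limit on this scale, whatever its initial shape. The Markov chain should also reach equilibrium in total variation on this scale.

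On the line the scaling limit is known. The KPZ fixed point was constructed in \cite{MQR} and the directed landscape in \cite{DOV}. Aggarwal, Corwin and Hegde \cite{ACH1,ACH2} proved that ASEP converges to them, jointly over general initial data; see also \cite{QS,DZ}.

On the ring, Baik, Liao and Liu \cite{BLL} found the limit of the totally asymmetric process (TASEP) from general initial data. Aggarwal, Corwin and Schmid \cite{ACS} then introduced the periodic directed landscape and obtained the first limit theorem for the partially asymmetric model. Their Theorem 5.9 treats initial data near equilibrium: the configurations must be stochastically sandwiched between Bernoulli measures of densities $\rho\pm CN^{-1/2}$, have the same number of particles, and have continuous limits. This excludes step data, and hence the convergence of ASEP to the landscape itself. Their Remark 5.10 leaves four extensions open: step data, relaxing the sandwiching, different fillings, and non-periodic data.

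For the mixing time, Schmid and Sly \cite{SS} proved that TASEP with $k$ particles mixes in time of order $N^2\min(k,N-k)^{-1/2}$, without cutoff. They record the same statement for ASEP as a conjecture of Lacoin \cite[Conjecture 1.3]{SS}, also made by Peres for $k=N/2$. It is listed as open in \cite[Section 1.3]{ACS}. The best upper bound for ASEP that we know of is Fill's $O(N^3)$ \cite{Fill}.

In this paper we prove all four extensions, and we prove the mixing conjecture at positive density.

\subsection{Overview of main results}\label{sec:overview}

Fix $q\in[0,1)$. A \textbf{height function} is a map $h\colon\Z\to\Z$ with increments $\pm1$ and $h(0)$ even. Its up-steps are the particles. Each site carries a Poisson clock of rate $1+q$. Each ring has an independent mark, which is $\downarrow$ with probability $1/(1+q)$ and $\uparrow$ otherwise. A ring at $x$ replaces $h(x)$ by
\begin{equation}\label{eq:update}
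\max\big(h(x-1),h(x+1)\big)-1\quad(\text{mark }\downarrow),\qquad \min\big(h(x-1),h(x+1)\big)+1\quad(\text{mark }\uparrow).
\end{equation}
Thus particles jump right at rate $1$ and left at rate $q$. The rule also applies to $h+c$ for any $c\in\R$. Using the same clocks for all initial data is the basic coupling.

We write $\Phi_{s,t}$ for the evolution from time $s$ to time $t$ when all clocks are independent. We write $\bar\Phi_{s,t}$ for the evolution when sites congruent modulo $N$ share one clock. On $N$-periodic particle configurations, $\bar\Phi$ is ASEP on the ring. The step data at $x$ is $\Delta_x(y)=-|y-x|$.

For a density $\rho\in(0,1)$, put $\chi=\rho(1-\rho)$ and
\[
\sigma=\sqrt{2\chi N},\qquad \tau=\frac{N^2}{2(1-q)\sigma},\qquad \nu=(1-q)(1-2\rho),\qquad \ell(x,t)=(2\rho-1)x-2(1-q)\chi t .
\]
Note that $\tau$ is of order $N^{3/2}$. The \textbf{rescaled} version of an evolving height function $h$ is
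\begin{equation}\label{eq:scaling}
(x,t)\longmapsto \sigma^{-1}(h-\ell)(Nx+\nu\tau t,\tau t),
\end{equation}
with linear interpolation in space. This is the scaling of \cite[Definition 5.8]{ACS}. We keep the symbols $\Phi,\bar\Phi,\Delta_x$ in rescaled coordinates, where $\Delta_x$ is normalized to vanish at $x$, so that $\Delta_x\le0$. The \textbf{periodic ASEP landscape} is
\[
\bar L^N(x,s;y,t):=\bar\Phi_{s,t}\Delta_x(y),
\]
interpolated linearly in $x$ as well.

A sequence $f^N$ of rescaled height functions is \textbf{admissible with limit} $f\colon\R\to[-\infty,\infty)$, where $f\not\equiv-\infty$, if the following hold.
\begin{itemize}
\item There is a constant $A$ with $f^N(x)\le A(1+|x|)$ for all $x$ and $N$.
\item We have $\limsup f^N(x_N)\le f(x)$ whenever $x_N\to x$, and for each $x$ we have $f^N(x_N)\to f(x)$ along some sequence $x_N\to x$.
\end{itemize}
This is the class of data that is treated on the line in \cite{MQR,ACH2}.

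Let $\Lp$ be the periodic directed landscape of \cite{ACS} on $\T=\R/\Z$. For $s<t$ and $x,y\in\R$, define its \textbf{lift} by
\begin{equation}\label{eq:lift}
\bar\cL(x,s;y,t):=\lim_{n\to\infty}\max\sum_{i=1}^n\Lp(x_{i-1},t_{i-1};x_i,t_i),\qquad t_i=s+\tfrac in(t-s).
\end{equation}
The maximum is over real $x=x_0,\dots,x_n=y$ with $|x_i-x_{i-1}|\le 1/100$.

\begin{thmalpha}\label{thm:A}
Fix $q\in[0,1)$ and $\rho\in(0,1)$. The limit \eqref{eq:lift} exists in probability, locally uniformly in $(x,y)$, and $\Lp(x,s;y,t)=\max_{j\in\Z}\bar\cL(x+j,s;y,t)$. As $N\to\infty$, the following limits hold in distribution, locally uniformly in the space variables, and jointly over any finite collection of pairs $s<t$ and of initial data.
\begin{enumerate}
\item[(i)] $\bar L^N(x,s;y,t)\to\bar\cL(x,s;y,t)$.
\item[(ii)] If $f^N$ is admissible with limit $f$, then $\bar\Phi_{s,t}f^N(y)\to\sup_{x\in\R}\big(f(x)+\bar\cL(x,s;y,t)\big)$.
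\item[(iii)] Let $\Delta^{\mathrm{per}}_x$ be the periodic step data that vanishes at $x$, with a block of $\lfloor\rho N\rfloor$ particles ending at $x$ in each period. Then $\bar\Phi_{s,t}\Delta^{\mathrm{per}}_x(y)\to\Lp(x,s;y,t)$.
\end{enumerate}
\end{thmalpha}

If $f$ is $1$-periodic, the limit in (ii) is $\sup_{x\in\T}(f(x)+\Lp(x,s;y,t))$. So (ii) extends \cite[Theorem 5.9]{ACS} to upper semi-continuous limits, with no domination assumption. A ring with $\rho N+\theta\sigma/2$ particles gives $f(x+1)=f(x)+\theta$, and $\theta$ may differ between the coupled systems. Random data independent of the clocks are covered by conditioning.

Next, consider ASEP on the ring with $k$ particles, whose equilibrium $\pi$ is uniform. Let $\tmix^{N,k}(\varepsilon)$ be the first unscaled time at which the total variation distance to $\pi$ is at most $\varepsilon$ from every initial configuration.

\begin{thmalpha}\label{thm:B}
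Fix $q\in[0,1)$ and $\mathfrak a>0$, and let $k=k_N$ satisfy $\mathfrak a\le k/N\le1-\mathfrak a$. For every $\varepsilon\in(0,1)$,
\[
0<\liminf_{N\to\infty}\frac{\tmix^{N,k}(\varepsilon)}{N^{3/2}}\le\limsup_{N\to\infty}\frac{\tmix^{N,k}(\varepsilon)}{N^{3/2}}<\infty,
\]
and cutoff does not occur. Moreover, there is $c>0$ such that every nonzero eigenvalue of the generator has real part at most $-cN^{-3/2}$.
\end{thmalpha}

TASEP satisfies an exact variational formula \cite{Sep}. This formula fails for $q>0$, and is recovered in the scaling limit in \cite{ACH2,DZ}. Our starting point is that it already holds before the limit, up to a polylogarithmic error. The next statement is in unscaled coordinates.

\begin{thmalpha}\label{thm:C}
For $q\in[0,1)$ and $p>0$ there is a constant $C$ such that, for every height function $f$, every $y\in\Z$ and every $t\ge C$, with probability at least $1-t^{-p}$,
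\[
0\le\Phi_{0,t}f(y)-\max_{x\in\Z}\big(f(x)+\Phi_{0,t}\Delta_x(y)\big)\le C\log^2t .
\]
\end{thmalpha}

\subsection{Further directions}

Like \cite[Theorem 5.9]{ACS}, Theorem~\ref{thm:A} concerns fixed times; we do not prove tightness in time. The mixing conjecture remains open when $\min(k,N-k)=o(N)$. We also do not prove a matching upper bound on the spectral gap, or convergence of the total variation profile.

\subsection{Localization method}

As in \cite{ACS}, we cut time into thin slabs, and in each slab we compare the periodic process with full-space processes that share its clocks in a window. In \cite{ACS} the comparison uses moderate deviations for second class particles, which is where the sandwiching assumption enters. We use a different argument.

Suppose that two height functions cross only once. We show that the evolution of their maximum exceeds the maximum of their evolutions by a Young diagram of logarithmic area. The reason is that the second class particles between them carry a censored ASEP, which is dominated by a blocking measure. This mechanism is due to Bal\'azs and Sepp\"al\"ainen \cite{BS}; see also \cite[Lemma B.1]{QS} and \cite{ACH2,BB2}. We add two observations. First, any height function is built from step data by logarithmically many rounds of such maxima, which gives Theorem~\ref{thm:C}. Second, the mechanism survives if one function is repeatedly cut off at a boundary. Together with stationary barriers, this shows that the periodic and full-space heights are \emph{equal} wherever they are not very low.

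To identify the limit we use a Lindeberg exchange of time slabs, an idea taken from Dauvergne and Zhang \cite{DZ}.

To prove mixing, we first reach a profile with a narrow spike, using time reversal. Two copies started near this profile soon agree exactly on an interval around the spike. That step uses a queueing comparison in the spirit of \cite{BBS}. The interval then spreads around the ring and closes up at a shock.

\subsection{Organization of the paper}

Section~\ref{sec:var} proves Theorem~\ref{thm:C}, and Section~\ref{sec:loc} proves the localization estimate. Sections~\ref{sec:conv} and~\ref{sec:mix} prove Theorems~\ref{thm:A} and~\ref{thm:B}, and are independent of each other. The appendix contains a bound for stationary ASEP. Results of \cite{ACS} are used only to identify our limit with $\Lp$.

\subsection{Notation}

Constants $c,C>0$ may change between lines and never depend on $N$. We write $\Phi_t=\Phi_{0,t}$, $c_q=\prod_{j\ge1}(1-q^j)$ and $\osc f=\sup f-\inf f$, and we write $d$ for distance on $\R$ or $\T$. We set $(F\diamond K)(y)=\sup_x(F(x)+K(x,y))$, and compose two kernels in the same way.

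\section{An approximate variational formula for ASEP}\label{sec:var}

This section uses unscaled coordinates.

\subsection{Orders and restrictions}

Write $f\preceq g$ if $g-f$ is non-decreasing, that is, if every particle of $f$ is a particle of $g$. In that case $f\preceq f\vee g\preceq g$. The update \eqref{eq:update} preserves both $\le$ and $\preceq$, and it commutes with adding constants. Since $f(x)+\Delta_x\le f$, for any clocks we have
\begin{equation}\label{eq:sub}
\Phi_tf\ge\max_x\big(f(x)+\Phi_t\Delta_x\big).
\end{equation}

For an interval $I$, possibly infinite, let $f_I=\max_{x\in I}(f(x)+\Delta_x)$. This is the lowest height function that equals $f$ on $I$. It has slope $+1$ to the left of $I$ and slope $-1$ to the right. Hence $f_{I\cup J}=f_I\vee f_J$, and
\begin{equation}\label{eq:ordered}
f_I\preceq g_J\qquad\text{for all $f,g$, whenever }\max I\le\min J .
\end{equation}
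The dynamics is symmetric under $h(x)\mapsto h(-x)$, so every statement below has a mirror image.

\subsection{The crossing lemma}

In this subsection the clocks are independent and are present only on a finite set $\Lambda$ of sites.

\begin{lemma}\label{lem:cross}
Let $f\preceq g$ be height functions, $m\in\mathbb N$, and let $b\colon[0,T]\to\Z\cup\{\infty\}$ be deterministic. Put $v_t=\Phi_tg$ and $w_t=\Phi_t(f\vee g)$. Let $u_t$ start from $f$. At each ring time $t$, let it be updated and then \textbf{cut}, that is, replaced by $(u_t)_{(-\infty,b(t)]}$.

Outside an event of probability at most $C(1+|\Lambda|T)q^{m/2}$, the following holds. If $v_t(b(t))-u_t(b(t))\ge2m$ at all ring times with $b(t)<\infty$, then for all $t\le T$,
\begin{equation}\label{eq:cross}
w_t\le (u_t\vee v_t)+2m,\qquad\text{and}\qquad w_t=u_t\vee v_t\ \text{ wherever }|u_t-v_t|\ge2m .
\end{equation}
Moreover, if $b\equiv\infty$, then $\P(w_T=u_T\vee v_T)\ge c_q$.
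\end{lemma}

\begin{proof}
A cut lowers $u$ in both orders. Hence $u_t\preceq w_t\preceq v_t$ and $w_t\ge u_t\vee v_t$ at all times. The \emph{label} $i_t=(v_t-u_t)/2$ is an integer-valued function with increments $0$ and $1$. On a bond where the increment is $0$, the functions $u_t,w_t,v_t$ have the same slope. Therefore
\[
w_t-\tfrac12(u_t+v_t)=H_t(i_t)
\]
for a function $H_t$ with increments $\pm1$, defined on the range of $i_t$. We have $H_0(i)=|i|$ and
\begin{equation}\label{eq:excess}
w_t-(u_t\vee v_t)=H_t(i_t)-|i_t| .
\end{equation}

Call a ring at $x$ \emph{hidden} if $i(x+1)-i(x-1)=2$ just before it. A hidden ring does not change $u$ or $v$, whatever its mark. Since $u+v$ is constant on $\{x-1,x,x+1\}$, it changes $H$ by the rule \eqref{eq:update} at the label $i(x)$. For any other ring, $i(x)$ equals $i(x-1)$ or $i(x+1)$, both before and after the update. Such an update does not change $H$.

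Whether a ring is hidden is decided by its past. We may therefore give each ring two independent marks, and use the second mark exactly when the ring is hidden. The trajectory of $(u,v)$, and hence the list of labels of the hidden rings, is then independent of the second marks.

Let $\mathcal Y$ be the set of functions $H\colon\Z\to\Z$ with increments $\pm1$ and $H(i)=|i|$ for all large $|i|$. These are Young diagrams, with area $|H|=\frac12\sum_i(H(i)-|i|)$. Consider the probability measure $\mu(H)=c_qq^{|H|}$ on $\mathcal Y$. The rule \eqref{eq:update} at a given label, with a random mark, is the heat bath update for $\mu$, so it preserves $\mu$. Sample $H_0^*\sim\mu$ independently, and evolve it by the hidden rings. Conditionally on the ring times and first marks, $H^*$ has law $\mu$ after each ring.

The number of partitions of $n$ grows subexponentially, so $\mu(|H|\ge m)\le Cq^{m/2}$. The expected number of rings is at most $2|\Lambda|T$. Thus $|H_t^*|<m$ for all $t\le T$, outside an event of the stated probability. In that case $H_t^*(i)\le|i|+2m$ for all $i$, with $H_t^*(i)=|i|$ for $|i|\ge m$.

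By \eqref{eq:excess}, it remains to show that $H_t\le H_t^*$ on the range of $i_t$. This holds at time $0$, and updates preserve it. Consider a cut at $b$, where $i(b)\ge m$. Then $H(i(b))=i(b)$, that is, $w(b)=v(b)$. Since $v-w$ is non-decreasing and non-positive, $w=v$ on $[b,\infty)$. So after the cut, $H(i)=i\le H^*(i)$ for all labels $i\ge i(b)$. The smaller labels are unaffected. This proves \eqref{eq:cross}.

Without cuts, $H_t\le H_t^*$ always holds, and $\P(|H_T^*|=0)=c_q$. This gives the last claim.
\end{proof}

\begin{corollary}\label{cor:var}
Let $f$ be a height function and let $I$ be an interval. The following statements hold for all $t\le T$.
\begin{enumerate}
\item[(i)] Let $I=I'\cup I''$, where the intervals $I'$ and $I''$ share at most an endpoint. Outside one exceptional event from Lemma~\ref{lem:cross}, we have $\Phi_tf_I=\Phi_tf_{I'}$ wherever $\Phi_tf_I\ge\Phi_tf_{I''}+4m$.
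\item[(ii)] If $I$ is finite, then outside at most $|I|$ such events,
\[
\Phi_tf_I\le\max_{x\in I}\big(f(x)+\Phi_t\Delta_x\big)+2m\lceil\log_2|I|\rceil .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:ordered}, Lemma~\ref{lem:cross} applies without cuts to $f_{I'}$ and $f_{I''}$. At a point as in (i), the first part of \eqref{eq:cross} gives $\Phi_tf_{I'}\ge\Phi_tf_{I''}+2m$. The second part then gives the claim.

For (ii), bisect $I$ repeatedly until only single sites remain, and apply the first part of \eqref{eq:cross} at each bisection. There are fewer than $|I|$ bisections, arranged in $\lceil\log_2|I|\rceil$ generations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The lower bound is \eqref{eq:sub}. Let $n=\lceil t^2\rceil$ and $I=\Lambda=[y-n,y+n]$. Influence reaches $y$ from distance $n$ only along a chain of $n$ rings at consecutive sites and increasing times. Such a chain exists with probability at most $2(2t)^n/n!$. Otherwise, for every initial condition $g$, the value $\Phi_tg(y)$ is unchanged if we delete the clocks outside $\Lambda$ and replace $g$ by $g_I$. Now apply Corollary~\ref{cor:var}(ii), with $m$ a large multiple of $\log t$.
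\end{proof}

\section{Localization of the periodic ASEP}\label{sec:loc}

\subsection{Conventions}

From now on we use the rescaled coordinates \eqref{eq:scaling}. In this section $\rho\in[\mathfrak a,1-\mathfrak a]$ may depend on $N$. The number $\delta>0$ is small, and $N\to\infty$ with $\delta$ fixed. Statements about $[0,\delta]$ apply equally to $[s,s+\delta]$. Points are rounded to sites, and constants are rounded to the right parity when we take a maximum. This costs $O(N^{-1/2})$, which all our inequalities can absorb.

An event is \textbf{negligible} if its probability is $O(N^{-p})$ for every $p$, uniformly in the initial data. We delete all full-space clocks outside the unscaled interval $[-N^2,N^2]$. As in the proof of Theorem~\ref{thm:C}, this affects bounded rescaled regions only on a negligible event. We use Section~\ref{sec:var} with $m=\lceil\log^2N\rceil$, and put $\eta=2m/\sigma=o(1)$. The exceptional events there are then negligible, and the error in Corollary~\ref{cor:var}(ii) is $o(1)$ for bounded $I$. Random initial data are handled by conditioning on the past.

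For an interval $W$ of length less than $1$, let $V$ be the half-open unit interval with the same center. Define clocks by using the periodic rings whose rescaled position lies in $V$, and independent rings elsewhere. At each time $V$ contains one site from every residue class. So these are independent Poisson clocks, and every periodic ring has a representative among them. We write $\Phi^W$ for the resulting full-space evolution. For $W+j$ with $j\in\Z$, we use translates of the same clocks and auxiliary variables.

Induction over the rings gives a \textbf{comparison principle}. Suppose two evolutions use the same rings in a fixed rescaled interval. If one lies below the other in that interval at time $0$, and in a neighborhood of its endpoints up to time $t$, then it does so in the whole interval up to time $t$.

\subsection{Stationary barriers}

Let $G^\lambda(x,t)$ be a full-space ASEP started from the Bernoulli measure of density $\rho+\lambda\sigma/(2N)$, independently of the clocks. We say it is \emph{based at} $z$ if $G^\lambda(z,0)=0$. The slope $\lambda$ may depend on $\delta$ but not on $N$. The next lemma is proved in Appendix~\ref{app}.

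\begin{lemma}\label{lem:stat}
For every $p$ and all large $N$, with probability at least $1-C_p\delta^p$,
\begin{equation}\label{eq:stat}
\big|G^\lambda(x,t)-\lambda(x-z)-\lambda^2t/4\big|\le\delta^{3/10}+\delta^{-11/30}\big(|x-z|+|\lambda|\delta\big)
\end{equation}
for all $|x-z|\le2$ and $t\le\delta$. The constant $C_p$ does not depend on $\lambda$ or $\delta$.
\end{lemma}

If $|\lambda|\le8/\delta$, the right side of \eqref{eq:stat} is at most $D:=\delta^{-1/2}$.

\begin{lemma}\label{lem:half}
Let $0<\lambda\le8/\delta$, and couple $G^0\preceq G^\lambda$, both based at $z$. Suppose both satisfy \eqref{eq:stat}. Outside a negligible event, the evolution of $G^\lambda(\cdot,0)_{[z,\infty)}$ equals $G^\lambda$ at all $(x,t)$ with $|x-z|\le2$, $t\le\delta$ and $\lambda(x-z)+\lambda^2t/4\ge3D$.
\end{lemma}

\begin{proof}
At time $0$ we have $G^\lambda\le G^0$ on $(-\infty,z]$. So the evolution of $G^\lambda(\cdot,0)_{(-\infty,z]}$ stays below $G^0$. At the points in question, $G^0\le D\le G^\lambda-D$. Apply Corollary~\ref{cor:var}(i).
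\end{proof}

The periodic process has no lateral boundary, since the edge of one window is the middle of another. This yields an a priori upper bound.

\begin{lemma}\label{lem:apriori}
Fix $A$. There is an event, whose complement has probability at most $C\delta^2$ for large $N$, on which the following holds. For every $A$-Lipschitz function $\psi$ and every $f\le\psi$, we have $\bar\Phi_tf\le\psi+\delta^{1/6}$ on $\R$ for all $t\le\delta$.
\end{lemma}

\begin{proof}
Let $\lambda=\delta^{-2/5}$. The right side of \eqref{eq:stat} is then at most $\delta^{1/5}+\lambda|x-z|/2$. For $z\in\lceil1/\delta\rceil^{-1}\Z$, take $G^{-\lambda}\preceq G^\lambda$ based at $z$, with the clocks of the window $[z-\frac14,z+\frac14]$. Let $B_z$ be the evolution of the maximum of their initial data, plus $\delta^{1/5}$. By Lemmas~\ref{lem:stat} and~\ref{lem:cross},
\[
\tfrac12\lambda|x-z|\le B_z(x,t)\le2\lambda|x-z|+3\delta^{1/5}\qquad\text{for }|x-z|\le\tfrac14,\ t\le\delta .
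\]
There are only $\lceil1/\delta\rceil$ such events up to translation, so they all hold with the required probability.

Let $T$ be the supremum of the times $t\le\delta$ up to which $\bar\Phi_tf\le\psi+1$ everywhere. The barrier $\psi(z)+B_z$ lies above $\psi$ in its window, and above $\psi+1$ where $\frac15\le|x-z|\le\frac14$. By comparison, $\bar\Phi_tf\le\psi(z)+B_z$ in the window for $t<T$. Choosing $z$ within $\delta$ of $x$ gives $\bar\Phi_tf(x)\le\psi(x)+\delta^{1/6}$ for all $x$ and all $t<T$.

The periodic ring times are discrete, and each ring changes the heights by at most $2/\sigma$. Between rings, the rescaled heights vary continuously in time, uniformly in space. So $T<\delta$ is impossible.
\end{proof}

\subsection{Exact comparison with the full-space process}

Let $W=[a,b]$ and $\beta>0$ satisfy $2\beta\le b-a<1-4\beta$. We call $[a+\beta,b-\beta]$ the \textbf{core} of $W$, and put $\kappa=\beta^2/2$.

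\begin{proposition}\label{pro:loc}
Fix $A$, $W$ and $\beta$. There is an event $\mathsf G$, with $\P(\mathsf G^c)\le C\delta^2$ for large $N$, such that the following holds. Let $\psi$ be $A$-Lipschitz and let $f\le\psi$. On $\mathsf G$ and outside a negligible event, at all sites of the core,
\begin{equation}\label{eq:loc}
\bar\Phi_\delta f\vee(\psi-\kappa/\delta)=\Phi^W_\delta f_W\vee(\psi-\kappa/\delta).
\end{equation}
The event $\mathsf G$ does not depend on $f$ or $\psi$, and it is the same for all integer translates of $W$.
\end{proposition}

\begin{proof}
Write $\Phi=\Phi^W$, $h_t=\Phi_tf_W$ and $\bar h_t=\bar\Phi_tf$.

\emph{Step 1: barriers.} Let $\lambda=\beta/\delta$, and take $G^0\preceq G^\lambda$ based at $b$. Let $g^+$ be the evolution of $G^\lambda(\cdot,0)_{[b,\infty)}+\psi(b)+2D$. Define $g^-$ as its mirror image, based at $a$, and put $g_t=g_t^-\vee g_t^+$. By \eqref{eq:ordered}, $g^-_t\preceq h_t\preceq g^+_t$.

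Let $\mathsf G$ be the event that Lemma~\ref{lem:apriori} applies and that the four stationary processes satisfy \eqref{eq:stat}. On $\mathsf G$, the following statements and their mirror images hold for $t\le\delta$:
\begin{align}
g_t&\le\psi-\kappa/\delta-1&&\text{on the core},\label{eq:F1}\\
g_0^+&\ge\psi&&\text{on }[b,b+2\beta],\label{eq:F2}\\
g_t^+&\ge(h_t\vee\bar h_t)+1&&\text{on }[b+\beta,b+2\beta].\label{eq:F3}
\end{align}
Indeed, $g^+\le G^\lambda+\psi(b)+2D$, and $\lambda(x-b)+\lambda^2t/4\le-3\beta^2/(4\delta)$ on the core. This gives \eqref{eq:F1}, while \eqref{eq:F2} is immediate from \eqref{eq:stat}. On $[b+\beta,b+2\beta]$, Lemma~\ref{lem:half} gives $g^+_t\ge\psi(b)+\beta^2/\delta$. There we also have $\bar h_t\le\psi(b)+A+1$ by Lemma~\ref{lem:apriori}. Finally $f_W\le G^0(\cdot,0)+\psi(b)+A+D$, so $h_t\le\psi(b)+A+2D$ there. This proves \eqref{eq:F3}.

\emph{Step 2: upper bound.} Let $\hat h_t=\Phi_t(f_W\vee g_0)$. By \eqref{eq:F2}, \eqref{eq:F3} and comparison, $\bar h_t\le\hat h_t$ on $[a-2\beta,b+2\beta]$. Apply Lemma~\ref{lem:cross} without cuts to $f_W\preceq g_0^+$, and then to $g_0^-\preceq f_W\vee g_0^+$. On $W$, this gives
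\begin{equation}\label{eq:upper}
\bar h_\delta\le(h_\delta\vee g_\delta)+2\eta,\qquad\text{and}\qquad\bar h_\delta\le h_\delta\ \text{ wherever }h_\delta\ge g_\delta+\eta .
\end{equation}

\emph{Step 3: the cut processes.} Let $u^+$ start from $f_W$ and be cut on the right at $b+\beta$ after every ring. Let $u^-$ be cut on the left at $a-\beta$ in the same way. Then $u^\pm\le h$. By \eqref{eq:F3}, Lemma~\ref{lem:cross} applies to $u=u^+$, $v=g^+$ and $w=\Phi(f_W\vee g_0^+)\ge h$.

At a point where $h_t\ge g_t^++2\eta$, the first part of \eqref{eq:cross} gives $u_t^+\ge g_t^++\eta$. The second part then gives $u_t^+=w_t\ge h_t$. By symmetry,
\begin{equation}\label{eq:agree}
u_t^\pm=h_t\qquad\text{wherever }h_t\ge g_t^\pm+2\eta .
\end{equation}

Suppose now that $h_\delta(y)\ge g_\delta(y)+5\eta$ at some site $y$. We claim that for every $t\le\delta$ there is a site $z_t$ with $h_t(z_t)\ge g_t(z_t)+3\eta$. Otherwise $h_t\le g_t+3\eta\le\Phi_tg_0+3\eta$ everywhere. Then $h_\delta\le\Phi_\delta g_0+3\eta\le g_\delta+4\eta$, by Lemma~\ref{lem:cross} for $g_0^-\preceq g_0^+$. This is a contradiction.

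The function $h_t-g_t^+$ is non-increasing and $h_t-g_t^-$ is non-decreasing. Hence $z_t\in J:=[a-\beta,b+\beta]$ by \eqref{eq:F3}. Also, \eqref{eq:agree} shows that
\begin{equation}\label{eq:overlap}
\begin{aligned}
&u_t^+=h_t\ \text{ at $z_t$, at its two neighbors, and at all sites to their left},\\
&u_t^-=h_t\ \text{ at $z_t$, at its two neighbors, and at all sites to their right}.
\end{aligned}
\end{equation}

\emph{Step 4: lower bound.} Under the same supposition, we show by induction over the rings that $u:=u^-\wedge u^+$ stays below $\bar h$ on $\R$. This is true at time $0$. Every periodic ring time is also a ring time of $\Phi$.

Consider a ring of $\Phi$ at a site $x\in J$. It is also a periodic ring. By \eqref{eq:overlap}, just before the ring, one of $u^\pm$ coincides with $u$ at $x$ and at both neighbors of $x$. By monotonicity of \eqref{eq:update}, that function is below $\bar h$ at $x$ after the ring. Nothing else changes in $J$. If the ring is outside $J$, nothing changes in $J$ at all. In both cases $u\le\bar h$ on $J$ after the ring.

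By \eqref{eq:overlap}, $u=u^+$ at the right end of $J$. After the cut, $u^+$ descends from there with maximal slope. Hence $u\le u^+\le\bar h$ to the right of $J$. The left side is symmetric, which completes the induction. By \eqref{eq:agree}, we conclude that $h_\delta(y)=u_\delta(y)\le\bar h_\delta(y)$.

Combining this with \eqref{eq:upper}, we have $\bar h_\delta=h_\delta$ at the sites of $W$ where $h_\delta\ge g_\delta+5\eta$. At the other sites of $W$, both are at most $g_\delta+7\eta$. Now \eqref{eq:F1} gives \eqref{eq:loc}.
\end{proof}

The \textbf{standard windows} are $W_z=[z-\frac15,z+\frac15]$ for $z\in\frac1{10}\Z$, with $\beta=\frac1{10}$ and $\kappa=\frac1{200}$. Their cores cover $\R$, and there are ten of them up to integer translation.

\section{Convergence to the periodic directed landscape}\label{sec:conv}

In this section $\rho$ is fixed. We use two facts about the full-space directed landscape $\cL$.
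\begin{itemize}
\item For fixed $\delta$, the function $(x,y)\mapsto\Phi_\delta\Delta_x(y)$ converges in distribution to $\cL(x,0;y,\delta)$, locally uniformly \cite[Corollary 2.12]{ACH1}.
\item With probability at least $1-C\delta^2$, we have $|\cL(x,0;y,\delta)+(x-y)^2/\delta|\le\frac12\delta^{1/4}$ for all $x,y\in[-1,1]$. This follows from \cite[Corollary 10.7]{DOV}.
\end{itemize}

\subsection{Approximation by short steps}

\begin{lemma}\label{lem:short}
Let $W$ and $\beta$ be as in Proposition~\ref{pro:loc}, and put $L^W(x,y)=\Phi^W_\delta\Delta_x(y)$. For each $R$ and all large $N$, the following hold with probability at least $1-C\delta^2$, where $C$ does not depend on $R$:
\begin{align}
|L^W(x,y)+(x-y)^2/\delta|&\le\delta^{1/4}&&\text{for }x,y\in W,\label{eq:shape}\\
\bar L^N(x,0;y,\delta)&=L^W(x,y)&&\text{for $y$ in the core and }|x-y|\le\beta/2,\label{eq:near}\\
\bar L^N(x,0;y,\delta)&\le\delta^{1/4}-\min\big(\kappa,(x-y)^2\big)/\delta&&\text{for $y$ in the core and }|x|\le R.\label{eq:far}
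\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{eq:shape} follows from the two facts above. Apply Proposition~\ref{pro:loc} with $\psi=0$ to each of the $O(N)$ functions $f=\Delta_x$. If $x\in W$, then $f_W=\Delta_x$, and \eqref{eq:shape} gives \eqref{eq:near} and \eqref{eq:far}. If $x\notin W$, then $f_W$ lies below $\Delta_a$ or $\Delta_b$. So $\Phi^W_\delta f_W\le-\kappa/\delta$ on the core, and \eqref{eq:far} follows.
\end{proof}

Fix $s<t$. Put $\delta=(t-s)/n$, $t_i=s+i\delta$ and $r=1/100$. Let $K_i(x,y)=\bar L^N(x,t_{i-1};y,t_i)$ if $|x-y|\le r$, and $K_i(x,y)=-\infty$ otherwise. Define $P_n=K_1\diamond\cdots\diamond K_n$, and abbreviate $\bar L^N_{s,t}=\bar L^N(\cdot,s;\cdot,t)$.

\begin{proposition}\label{pro:steps}
Fix $A$ and $R$, and let $n$ be large. There is an event $\mathsf H_n$, with $\P(\mathsf H_n^c)\le C/n$ for large $N$, on which $P_n\ge-Cn^{3/4}$ on $[-R,R]^2$. For each $f\le A(1+|x|)$, on $\mathsf H_n$ and outside a negligible event, we have on $[-R,R]$ that
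\begin{equation}\label{eq:steps}
f\diamond P_n\le f\diamond\bar L^N_{s,t}\le\bar\Phi_{s,t}f\le\max\big(f\diamond P_n+o(1),\,-cn\big).
\end{equation}
Here $c,C$ do not depend on $n$, and $o(1)\to0$ as $N\to\infty$, uniformly in $f$.
\end{proposition}

\begin{proof}
Let $\mathsf H_n$ be the event that Lemma~\ref{lem:apriori}, Proposition~\ref{pro:loc} and Lemma~\ref{lem:short} apply in all $n$ slabs and all standard windows. On this event,
\begin{equation}\label{eq:K}
|K_i(x,y)+(x-y)^2/\delta|\le\delta^{1/4}\qquad\text{for }|x-y|\le r .
\end{equation}
Following a straight line gives the lower bound on $P_n$. The first two inequalities in \eqref{eq:steps} follow from \eqref{eq:sub}.

Let $\psi(x)=A(1+|x|)$ and $f_i=\bar\Phi_{s,t_i}f$. By Lemma~\ref{lem:apriori}, $f_i\le\psi+n\delta^{1/6}$, and we note that $n\delta^{1/6}=o(1/\delta)$ as $n\to\infty$. Let $y$ lie in the core of a standard window $W$. Proposition~\ref{pro:loc} and Corollary~\ref{cor:var}(ii) give
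\[
f_i(y)\le\max\Big(\psi(y)+n\delta^{1/6}-\kappa/\delta,\ \max_{x\in W}\big(f_{i-1}(x)+L^W(x,y)\big)+o(1)\Big).
\]
By \eqref{eq:shape}, each term with $|x-y|>r$ is at most $\psi(y)+A+1+n\delta^{1/6}-r^2/\delta$. By \eqref{eq:near}, $L^W=K_i$ in the other terms. So, on any fixed bounded set,
\[
f_i\le\max\big(\psi-r^2/(2\delta),\ f_{i-1}\diamond K_i+o(1)\big).
\]
By \eqref{eq:K}, $\psi\diamond K_i\le\psi+2\delta^{1/4}$. Iterating the last display $n$ times, which involves only the interval $[-R-nr,R+nr]$, yields
\[
f_n\le\max\big(\psi-r^2/(2\delta)+2n\delta^{1/4},\ f\diamond P_n+o(1)\big).
\]
For large $n$, the first entry is at most $-cn$ on $[-R,R]$.
\end{proof}

\subsection{Subsequential limits}\label{sec:subseq}

Let $\D\subset\R$ be a countable $\mathbb Q$-vector space that contains $1$ and the times of interest. In the rest of this section all times lie in $\D$.

\begin{lemma}\label{lem:subseq}
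Each $\bar L^N_{s,t}$ is tight for locally uniform convergence. Let $(\bar\cM_{s,t})$ be a joint subsequential limit. Then the following hold.
\begin{enumerate}
\item[(a)] Almost surely, for every $A$, $\bar\cM_{s,t}(x,y)+A|x|\to-\infty$ as $|x|\to\infty$, locally uniformly in $y$.
\item[(b)] If $f^N$ is admissible with limit $f$, then $\bar\Phi_{s,t}f^N\to f\diamond\bar\cM_{s,t}$ along the subsequence, jointly with the landscape.
\item[(c)] The kernels are invariant under $(x,y)\mapsto(x+1,y+1)$, are independent over disjoint time intervals, and satisfy $\bar\cM_{s,u}\diamond\bar\cM_{u,t}=\bar\cM_{s,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $f=\Delta_x$ in \eqref{eq:steps} shows that on $\mathsf H_n$, outside a negligible event,
\begin{equation}\label{eq:LP}
\bar L^N_{s,t}=P_n+o(1)\qquad\text{on }[-R,R]^2 .
\end{equation}
By \eqref{eq:K}, a sequence with a step longer than $r/2$ has total weight at most $n\delta^{1/4}-r^2/(4\delta)$. So it is not optimal for $P_n$, and the endpoints of an optimal sequence can be moved by up to $r/2$. The modulus of continuity of $P_n$ is therefore bounded by the sum of those of $K_1$ and $K_n$. These are tight by \eqref{eq:near}. Since $\P(\mathsf H_n^c)\le C/n$ and $n$ is arbitrary, tightness follows.

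For (a), apply \eqref{eq:steps} to $f=A|x|+\Delta_x$, for all sites $x$ in an arbitrary bounded set with $|x|>R+nr+1$. Here $f\diamond P_n\le-c\sqrt N$ on $[-R,R]$. Passing to the limit, with probability at least $1-C/n$ we have $A|x|+\bar\cM_{s,t}(x,y)\le-cn$ for all $|x|>R+nr+1$ and $|y|\le R$. Let $n\to\infty$.

For (b), admissibility gives a bounded interval on which $\max f^N$ is bounded below. So for large $n$, the first entry on the right of \eqref{eq:steps} is the larger one. On $\mathsf H_n$ we get
\[
\bar\Phi_{s,t}f^N(y)=\max_{|x|\le R+nr}\big(f^N(x)+\bar L^N_{s,t}(x,y)\big)+o(1)\qquad\text{for }|y|\le R .
\]
Use a Skorokhod coupling for the landscape. By admissibility, the maximum is asymptotically between the suprema of $f(x)+\bar\cM_{s,t}(x,y)$ over $|x|<R+nr$ and over $|x|\le R+nr$, uniformly in $y$. By (a), both suprema equal $(f\diamond\bar\cM_{s,t})(y)$ with probability tending to $1$ as $n\to\infty$.

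In (c), periodicity and independence are inherited from the clocks. For the composition law, apply the argument for (b) on $[u,t]$ to $f^N=\bar L^N_{s,u}(x,\cdot)$. These data are independent of the later clocks, and their global maxima are tight by Lemma~\ref{lem:apriori}. This proves the identity for rational $x$. It extends to all $x$ by continuity and (a).
\end{proof}

\subsection{Uniqueness}

\begin{definition}
A \textbf{local landscape} is a family of random continuous kernels $\cM_{s,t}\colon\T^2\to\R$ that are independent over disjoint time intervals, satisfy $\cM_{s,u}\diamond\cM_{u,t}=\cM_{s,t}$, and have the following properties as $\delta\to0$, uniformly in $s$.
\begin{enumerate}
\item[(L1)] Let $U\ne\T$ be a closed arc, and let $r'>0$ be small enough in terms of $U$. Then the restrictions of $\cM_{s,s+\delta}$ and of $\cL(\cdot,0;\cdot,\delta)$ to $\{(x,y):y\in U,\ |x-y|\le r'\}$ are at total variation distance $o(\delta)$.
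\item[(L2)] For every $r'>0$, with probability $1-o(\delta)$, $\cM_{s,s+\delta}(x,y)\le-\delta^{-1/2}$ whenever $d(x,y)\ge r'$.
\end{enumerate}
It \textbf{preserves bridges} if, for an independent Brownian bridge $B$ on $\T$ with variance parameter $2$, the function $B\diamond\cM_{s,t}$ has the law of $B$ up to an additive constant.
\end{definition}

\begin{proposition}\label{pro:unique}
If $\cM$ and $\cM'$ are local landscapes and $\cM$ preserves bridges, then they have the same law.
\end{proposition}

\begin{proof}
By independence and composition, it suffices to compare $\cM_{s,t}$ and $\cM'_{s,t}$ for fixed $s<t$. Take $\cM$, $\cM'$ and bridges $B_1,\dots,B_p$ all independent, and fix continuous functions $\phi_1,\dots,\phi_p$ on $\T$. With $t_i$ and $\delta$ as before, put
\[
X_j^{(i)}=\max_y\big((B_j\diamond\cM_{s,t_i}\diamond\cM'_{t_i,t})(y)+\phi_j(y)\big),
\]
omitting kernels over empty time intervals. We claim that $(B,X^{(i)})$ and $(B,X^{(i+1)})$ are at total variation distance $o(\delta)$, uniformly in $i$.

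Let $F_j=B_j\diamond\cM_{s,t_i}$ and $E_j(y)=\max_z(\cM'_{t_{i+1},t}(y,z)+\phi_j(z))$. Both vectors have coordinates
\begin{equation}\label{eq:X}
\max_{x,y}\big(F_j(x)+\cK(x,y)+E_j(y)\big),
\end{equation}
with $\cK=\cM'_{t_i,t_{i+1}}$ or $\cK=\cM_{t_i,t_{i+1}}$. In both cases $\cK$ is independent of $(B,F,E)$. Fix $6p$ disjoint closed arcs $Q_a$ of positive length. Choose $r'$ so that (L1) holds for the closures of their complements.

Up to a constant, $F_j$ is a Brownian bridge. So with probability $1-o(\delta)$, we have $\osc F_j\le\delta^{-1/4}$ and $F_j(x)-F_j(y)\le\delta^{1/4}+d(x,y)^2/\delta$ for all $x,y$. By (L1), with probability $1-o(\delta)$ we have $|\cK(x,y)+d(x,y)^2/\delta|\le\delta^{1/4}$ whenever $d(x,y)\le r'$. On these events and the event in (L2),
\[
F_j-\delta^{1/4}\le F_j\diamond\cK\le F_j+2\delta^{1/4},
\]
and every maximizer in \eqref{eq:X} has $d(x,y)\le r'$ and
\[
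y\in S_j:=\big\{F_j+E_j\ge\max(F_j+E_j)-3\delta^{1/4}\big\}.
\]

The probability that $S_j$ meets six given arcs, say $Q_1,\dots,Q_6$, is $O(\delta^{5/4})$. To see this, choose smooth functions $e_1,\dots,e_5$, where $e_a$ equals $1$ on $Q_a$ and $0$ on the other five arcs. Modulo constants, they are linearly independent elements of the Cameron--Martin space of the bridge. Hence, modulo constants, $F_j=\sum_a\xi_ae_a+F^\perp$. Here $\xi$ is a fixed non-degenerate Gaussian vector in $\R^5$, independent of $(F^\perp,E_j)$. For $a\le5$, the difference
\[
\max_{Q_a}(F_j+E_j)-\max_{Q_6}(F_j+E_j)
\]
equals $\xi_a$ plus a function of $(F^\perp,E_j)$. If $S_j$ meets all six arcs, these five differences lie in $[-3\delta^{1/4},3\delta^{1/4}]$. This has probability $O(\delta^{5/4})$.

So with probability $1-o(\delta)$, each $S_j$ meets at most five arcs, and some arc $Q$ is missed by all of them. The first such arc is a function of $(F,E)$. Except with probability $o(\delta)$, the maximum in \eqref{eq:X} may then be restricted to $y\notin Q$ and $d(x,y)\le r'$. Conditioning on $(B,F,E)$ and applying (L1) to both kernels proves the claim.

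Summing over $i$ and letting $n\to\infty$ shows that $(B,X^{(0)})$ and $(B,X^{(n)})$ have the same law. The bridge has full support modulo constants, and $X$ is continuous in $B$. Hence the conditional laws agree for every deterministic choice of continuous functions $B_j$. Take $B_j=-\lambda d(\cdot,x_j)$ and $\phi_j=-\lambda d(\cdot,y_j)$, and let $\lambda\to\infty$. This identifies the finite-dimensional distributions of $\cM_{s,t}$ and $\cM'_{s,t}$.
\end{proof}

\begin{remark}
Theorem 2.20 of \cite{ACS} contains a uniqueness assertion whose hypothesis involves rectangles of a single width. We do not use it. Arcs of one small length cannot suffice, since the lift of the landscape of period $1/2$, wrapped with period $1$, looks the same on such arcs. This is why (L1) involves all proper arcs.
\end{remark}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
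Let $\bar\cM$ be a subsequential limit, and put $\cM_{s,t}(x,y)=\max_{j\in\Z}\bar\cM_{s,t}(x+j,y)$. By Lemma~\ref{lem:subseq}, these are continuous kernels on $\T^2$, with independent increments and the composition law.

Now pass to the limit in Lemma~\ref{lem:short}, jointly with $L^W$. For the standard windows, \eqref{eq:far} gives (L2). Together with \eqref{eq:shape} and \eqref{eq:near}, it also shows that with probability at least $1-C\delta^2$,
\begin{equation}\label{eq:wrap}
\cM_{s,s+\delta}(x,y)=\bar\cM_{s,s+\delta}(x,y)\qquad\text{whenever }|x-y|\le r .
\end{equation}
Every closed arc $U\neq\T$ lies in the core of some window, so \eqref{eq:near} and \eqref{eq:wrap} give (L1). The uniform measure on configurations with $\lfloor\rho N\rfloor$ particles is stationary, and its rescaled height function converges to a Brownian bridge. By Lemma~\ref{lem:subseq}(b), $\cM$ preserves bridges. So Proposition~\ref{pro:unique} shows that the law of $\cM$ does not depend on the subsequence.

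By \eqref{eq:LP} and \eqref{eq:wrap}, with probability at least $1-C/n$, the kernel $\bar\cM_{s,t}$ agrees on $[-R,R]^2$ with the $n$-th maximum in \eqref{eq:lift}, formed from $\cM$. Thus $\bar\cM$ is the lift of $\cM$, and its law is also unique. Hence the whole sequence converges.

It remains to see that $\Lp$ is a local landscape. It is continuous, has independent increments and satisfies the composition law \cite[Proposition 2.19, Theorem 2.20]{ACS}. We use two further statements from that paper.
\begin{itemize}
\item On a rectangle of any fixed width less than $1$ and of height $\delta$, the values of $\Lp$ at pairs with $|x-y|\le1/8$ are within total variation distance $Ce^{-c\delta^{-1/2}}$ of those of $\cL$ \cite[Theorem 2.20(i)]{ACS}.
\item With probability at least $1-C\delta^{-1}e^{-c\delta^{-1/2}}$, its values in such a slab at pairs with $d(x,y)>1/8$ are at most $-1/(300\delta)$ \cite[Lemma 4.10]{ACS}.
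\end{itemize}
These give (L1) and (L2). They are stated for times in $[0,1]$, which suffices because $\Lp$ is extended to all times by composing independent copies. By Proposition~\ref{pro:unique}, $\cM$ has the law of $\Lp$. This proves the claims about the lift, as well as (i) and (ii).

For (iii), write $\Delta_x^{\mathrm{per}}=\max_j(\Delta_{x+j}+j\theta_N)$, where $\theta_N\to0$. By monotonicity, $\bar\Phi_{s,t}\Delta_x^{\mathrm{per}}$ is at least $\max_j(\bar L^N_{s,t}(x+j,\cdot)+j\theta_N)$. For the upper bound, apply \eqref{eq:steps} to all sites $x\in[-R,R]$ at once, and use
\[
\Delta_{x+j}(z)+\bar L^N_{s,t}(z,y)\le\bar L^N_{s,t}(x+j,y).
\]
On $\mathsf H_n$, this bounds $\bar\Phi_{s,t}\Delta_x^{\mathrm{per}}$ by the same maximum over a bounded set of $j$, plus $o(1)$. Now (i) and Lemma~\ref{lem:subseq}(a) give (iii).
\end{proof}

\section{Mixing time of the periodic ASEP}\label{sec:mix}

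In this section $\rho=k/N$, so that rescaled height functions on the ring are $1$-periodic. We use a second small parameter $\zeta$. An event holds \textbf{with high probability} if its probability tends to $1$ when first $N\to\infty$, then $\zeta\to0$, and then $\delta\to0$. We write $o(1)$ for quantities that tend to $0$ in probability in this limit. Put $L(x,y)=\Phi_\delta\Delta_x(y)$.

\subsection{Full-space estimates}

We use three results about ASEP on $\Z$.
\begin{itemize}
\item \emph{One-point limit} \cite[Theorem 3]{TW}. For fixed $x,y,\delta$, the variable $\delta^{-1/3}(L(x,y)+(x-y)^2/\delta)$ converges to the GUE Tracy--Widom law, uniformly in $\rho\in[\mathfrak a,1-\mathfrak a]$.
\item \emph{Color-position symmetry} \cite{AAV}, \cite[Theorem 3.1 and Remark 3.3]{BB1}. Start the multi-species ASEP with distinct colors, with priority decreasing from left to right. At a fixed time, the permutation of positions has the same law as its inverse.
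\item \emph{Two-species equilibrium} \cite[Section 3]{Mar}. Let $\rho_-<\rho_+$. Consider a stationary discrete-time queue with independent Bernoulli arrivals of rate $\rho_-$ and services of rate $\rho_+$. A service that coincides with an arrival produces a departure. Any other service is unused with probability $q^n$ if the queue has length $n$, and otherwise produces a departure. Regard departures as first class particles and unused services as second class particles. Up to reflection, this gives a stationary coupling of two ordered ASEPs with Bernoulli marginals $\rho_\pm$.
\end{itemize}

\begin{lemma}\label{lem:lln}
Uniformly over $x,y$ in an interval of length $1$, we have $\delta L(x,y)\le-(x-y)^2+o(1)$. For fixed $x$, we have $\delta L(x,y)=-(x-y)^2+o(1)$ uniformly over $|y-x|\le1/2$.
\end{lemma}

\begin{proof}
By \eqref{eq:sub}, $L(x,y)\le G^\lambda(y,\delta)-G^\lambda(x,0)$. Taking $\lambda=\theta/\delta$ in Lemma~\ref{lem:stat} gives $\delta L(x,y)\le\theta(y-x)+\theta^2/4+o(1)$. Minimizing over a fine finite set of $\theta\in[-2,2]$ gives the upper bound.

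Now let $\lambda=8/\delta$, and base $G^\lambda$ at $x$. We have $\Delta_x\preceq G^\lambda(\cdot,0)_{[x,\infty)}$. So by Lemma~\ref{lem:half}, with high probability,
\begin{equation}\label{eq:incr}
G^\lambda(\cdot,\delta)-L(x,\cdot)\quad\text{is non-decreasing on }[x-1,x+1].
\end{equation}
Hence $\delta L(x,y)\ge\delta L(x,y')-8(y'-y)-o(1)$ for $y<y'$ in this interval. The lower bound follows from the one-point limit on a fine finite mesh of points $y'$.
\end{proof}

\begin{lemma}\label{lem:coal}
With high probability, $L(\zeta,\cdot)-L(-\zeta,\cdot)$ is constant on $[-\frac12,\frac12]$.
\end{lemma}

\begin{proof}
The event says that no color starting in $[-\zeta,\zeta]$ lies in $[-\frac12,\frac12]$ at time $\delta$. Apply color-position symmetry, then a reflection and a translation. The event then has the same probability as the event that $L(\frac12,\cdot)-L(-\frac12,\cdot)$ is constant on $[-\zeta,\zeta]$.

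Let $\lambda=8/\delta$, and couple $G^{-\lambda}\preceq G^\lambda$ in the two-species equilibrium. By \eqref{eq:incr} and its mirror image, with high probability we have on $[-\zeta,\zeta]$ that
\[
G^{-\lambda}(\cdot,\delta)\preceq L(-\tfrac12,\cdot)\preceq L(\tfrac12,\cdot)\preceq G^\lambda(\cdot,\delta).
\]
So it suffices to show that, with high probability, $2\zeta N$ consecutive time slots of the queue contain no unused service.

The queue length is a birth and death chain. Its stationary law is proportional to $\varrho^n/\prod_{j\le n}(1-q^j)$, where
\[
\varrho=\frac{\rho_-(1-\rho_+)}{\rho_+(1-\rho_-)}\ge1-C\lambda N^{-1/2}.
\]
Each length therefore has probability at most $(1-\varrho)/c_q$. So the queue starts above $2\zeta^{1/3}\sqrt N$, except with probability $C\lambda\zeta^{1/3}$.

The number of services minus arrivals is a random walk. Over $2\zeta N$ slots, its mean is $O(\lambda\zeta\sqrt N)$ and its variance is $O(\zeta N)$. For small $\zeta$, Kolmogorov's inequality shows that it stays below $\zeta^{1/3}\sqrt N$, except with probability $C\zeta^{1/3}$. The queue then stays above $\zeta^{1/3}\sqrt N$. The chance of an unused service at such lengths is at most $Nq^{\zeta^{1/3}\sqrt N}$, which tends to $0$.
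\end{proof}

\subsection{Coalescence on the ring}

\begin{lemma}\label{lem:osc}
For every small $t>0$ there is $K$ such that, for all large $N$ and every initial condition $f$ on the ring, $\P(\osc\bar\Phi_tf\le K)\ge3/4$.
\end{lemma}

\begin{proof}
Let $\delta=t/100$. We may assume that $\max f=f(0)=0$. By Lemma~\ref{lem:apriori}, $\bar\Phi_tf\le100$ with high probability. By Proposition~\ref{pro:loc} for the standard windows and Lemma~\ref{lem:lln}, with high probability
\[
\bar L^N(x,i\delta;y,(i+1)\delta)\ge-\kappa/\delta\qquad\text{for all }0\le i<100,\ x\in\tfrac1{100}\Z,\ |y-x|\le\tfrac1{100}.
\]
Every $y\in[-\frac12,\frac12]$ is reached from $0$ by $100$ such steps. So \eqref{eq:sub} gives $\bar\Phi_tf\ge-100\kappa/\delta$.
\end{proof}

Let $\gamma=1/400$, which is smaller than $\kappa=1/200$. Define the \textbf{spike}
\[
S(x)=-\frac\gamma\delta\min\Big(\frac{d(x,\Z)}\zeta,1\Big).
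\]

\begin{proposition}\label{pro:spike}
Fix $K$. Let $\delta$ be small, let $\zeta$ be small in terms of $\delta$, and let $N$ be large. Suppose that $f,f'$ are height functions on the ring with $k$ particles, each within $K$ of $S$ up to an additive constant. Then under the basic coupling, their particle configurations agree at time $400\delta$ with probability at least $c_q/2$.
\end{proposition}

\begin{proof}
Normalize so that $|f-S|,|f'-S|\le K$. Let $h_j=\bar\Phi_{j\delta}f$ and $h_j'=\bar\Phi_{j\delta}f'$. In the step from $j$ to $j+1$, for a standard window $W$, write $\Phi$ for $\Phi^W_{j\delta,(j+1)\delta}$.

\emph{Step 1: the shape.} Put $U_0=\delta S$, and $U_j(y)=\max(-d(y,\Z)^2/j,-\gamma)$ for $j\ge1$. Then
\begin{equation}\label{eq:HL}
U_{j+1}(y)=\max_x\big(U_j(x)-(x-y)^2\big),
\end{equation}
exactly for $j\ge1$, and up to $O(\zeta)$ for $j=0$. All maximizers lie within $\sqrt\gamma=1/20$ of $y$. Suppose that $j\ge1$ and $d(y,\Z)^2<(j+1)\gamma$. Then the maximizers are the points $i+(y-i)j/(j+1)$, where $i$ is an integer nearest to $y$.

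We claim that with high probability, for $0\le j<400$, we have $\delta h_{j+1}=U_{j+1}+o(1)$ uniformly. We also claim that for $y$ in the core of $W$, and for each of finitely many intervals $I\subset W$,
\begin{equation}\label{eq:step}
h_{j+1}(y)=\Phi(h_j)_W(y),\qquad\delta\,\Phi(h_j)_I(y)\le\max_{x\in I}\big(U_j(x)-(x-y)^2\big)+o(1).
\end{equation}
We argue by induction. The inequality follows from Corollary~\ref{cor:var}(ii) and Lemma~\ref{lem:lln}. A matching lower bound for $I=W$ follows from \eqref{eq:sub} and Lemma~\ref{lem:lln}, with $x$ in a fine finite mesh that contains the integers. Thus $\delta\,\Phi(h_j)_W=U_{j+1}+o(1)\ge-\gamma-o(1)$ on the core.

By Lemma~\ref{lem:apriori}, we may use the constant $\psi=K+400$ in Proposition~\ref{pro:loc}. Since $\gamma<\kappa$, the truncation in \eqref{eq:loc} has no effect, and the claim follows. The same statements hold for $h'$.

\emph{Step 2: agreement on an interval.} Let $r_j=j/(400+j)$, and note that $r_j^2<j\gamma$. Take $W=W_0$ and $|y|\le r_1$. By \eqref{eq:step}, the two components of $W\setminus[-\zeta,\zeta]$ contribute at most $(-\gamma+o(1))/\delta$. On the other hand, $\delta h_1(y)\ge-r_1^2-o(1)$. Two applications of Corollary~\ref{cor:var}(i) give
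\[
h_1(y)=\Phi f_{[-\zeta,\zeta]}(y).
\]
By \eqref{eq:ordered}, $\Delta_{-\zeta}\preceq f_{[-\zeta,\zeta]}\preceq\Delta_\zeta$. Lemma~\ref{lem:coal} therefore shows that $h_1$ has the same increments as $L(\zeta,\cdot)$ on $[-r_1,r_1]$. So does $h_1'$.

Add the constant $h_1(0)-h_1'(0)$ to $h'$. This constant is $o(1)/\delta$, so Step 1 is unaffected. With high probability, we now have $h_1=h_1'$ on $[-r_1,r_1]$.

\emph{Step 3: spreading.} Suppose that $h_j=h_j'$ on $[-r_j,r_j]$, where $1\le j\le398$. Let $|y|\le r_{j+1}$, and note that $r_{j+1}<\frac12$. Let $y$ lie in the core of $W$, and put $I=W\cap[-r_j,r_j]$. The unique maximizer in \eqref{eq:HL} is $jy/(j+1)$. It lies in the interior of $I$, because
\[
\frac{jr_{j+1}}{j+1}=\frac j{401+j}<r_j .
\]
By compactness and \eqref{eq:step}, each component of $W\setminus I$ contributes at most $h_{j+1}(y)-c/\delta$, for an absolute constant $c>0$. Corollary~\ref{cor:var}(i) gives
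\[
h_{j+1}(y)=\Phi(h_j)_I(y)=\Phi(h'_j)_I(y)=h'_{j+1}(y).
\]
By induction, with high probability $h_{399}=h'_{399}$ on $[-r_{399},r_{399}]+\Z$. The same argument with $j=399$ gives $h_{400}=h'_{400}$ on $[-\frac25,\frac25]$.

\emph{Step 4: closing the ring.} It remains to treat the core $[\frac25,\frac35]$ of $W=W_{1/2}$. Write $W=I^-\cup I^0\cup I^+$, where $I^0=[r_{399},1-r_{399}]$ and $I^\pm$ are the intervals to its right and left. Put $g=h_{399}\vee h'_{399}$. Then $g=h_{399}=h'_{399}$ on $I^\pm$, so
\begin{equation}\label{eq:sandwich}
g_{I^-}\vee g_{I^+}\le(h_{399})_W\le g_W,\qquad g_{I^-}\vee g_{I^+}\le(h'_{399})_W\le g_W .
\end{equation}
For $y$ in the core, the maximizers in \eqref{eq:HL} are within $399/800<r_{399}$ of $\Z$. So they avoid $I^0$. The inequality in \eqref{eq:step} also holds for $g$. Hence, with high probability, $\Phi g_{I^0}\le\Phi g_W-c/\delta$ on the core.

By the last part of Lemma~\ref{lem:cross}, with probability at least $c_q$,
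\[
\Phi g_W=\Phi g_{I^-\cup I^0}\vee\Phi g_{I^+}\qquad\text{everywhere}.
\]
Assume this, and let $y$ be in the core. Either $\Phi g_W(y)=\Phi g_{I^+}(y)$, or $\Phi g_W(y)=\Phi g_{I^-\cup I^0}(y)$. In the second case, Corollary~\ref{cor:var}(i) shows that this value equals $\Phi g_{I^-}(y)$. In both cases, $\Phi g_W(y)\le\Phi(g_{I^-}\vee g_{I^+})(y)$. Now \eqref{eq:sandwich} and \eqref{eq:step} give $h_{400}(y)=h'_{400}(y)$.

All the other events used above hold with high probability, uniformly in $f$ and $f'$. This proves the proposition.
\end{proof}

\subsection{Bounds on the mixing time}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $d_N(t)$ be the largest total variation distance to $\pi$ at rescaled time $t$. Let $\bar d_N(t)\ge d_N(t)$ be the largest distance between the laws from two initial configurations. We will show that
\begin{equation}\label{eq:twobounds}
\limsup_{N\to\infty}\bar d_N(t)<1\quad\text{for every }t>0,\qquad\lim_{t\to0}\liminf_{N\to\infty}d_N(t)=1 .
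\end{equation}
Under $\pi$, the rescaled height function converges to a Brownian bridge, up to an additive constant.

For the first bound, fix a small $t$, and take $K$ from Lemma~\ref{lem:osc}. Choose $\delta\le t/400$ and $\zeta$ so that Proposition~\ref{pro:spike} holds with the constant $2K+1$. Let $\mathsf S$ be the set of configurations whose height function is within $1$ of $S$, up to a constant. The bridge has full support, so $\pi(\mathsf S)\ge c>0$ for large $N$.

Run two arbitrary initial conditions under the basic coupling. With probability at least $1/2$, both have oscillation at most $K$ at time $t$. At that time, start a third copy $h$ from an independent sample of $\pi$, driven by the same clocks.

The time reversal of $h$ is a ring ASEP with left and right exchanged, so Lemma~\ref{lem:osc} applies to it. Hence, given $h$ at time $2t$, its oscillation at time $t$ is at most $K$ with probability at least $3/4$. Thus, with probability at least $\frac34\pi(\mathsf S)$, the copy $h$ has oscillation at most $K$ at time $t$ and lies in $\mathsf S$ at time $2t$. This event is independent of the clocks before time $t$.

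By monotonicity, the oscillation of the difference of two coupled height functions never increases. So with probability at least $\frac38\pi(\mathsf S)$, both original copies are within $2K+1$ of $S$ at time $2t$, up to constants. Proposition~\ref{pro:spike} now gives
\[
\bar d_N(3t)\le1-\tfrac3{16}c_q\,\pi(\mathsf S).
\]
Since $\bar d_N$ is non-increasing, the first bound in \eqref{eq:twobounds} follows.

For the second bound, start from $f=\Delta_0^{\mathrm{per}}\le0$. On $W=W_{1/2}$ we have $f\le-c\sqrt N$. By Corollary~\ref{cor:var}(ii), Lemma~\ref{lem:lln} and Proposition~\ref{pro:loc}, with high probability $\bar\Phi_\delta f(\frac12)\le-\kappa/\delta$. By the last two of these results, also
\[
\bar\Phi_\delta f(0)\ge\bar L^N(0,0;0,\delta)\ge-\kappa/(2\delta).
\]
The oscillation at time $\delta$ is thus at least $\kappa/(2\delta)$ with high probability, whereas it is tight under $\pi$. This proves \eqref{eq:twobounds}.

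The function $\bar d_N$ is submultiplicative, so $d_N(t)\le Ce^{-ct}$ for large $N$. Together with the second bound in \eqref{eq:twobounds}, this shows that $\tmix^{N,k}(\varepsilon)$ is of order $\tau$, that is, of order $N^{3/2}$.

In particular, $\tmix^{N,k}(1/2)\ge t_0\tau$ for some $t_0>0$ and all large $N$. The first bound in \eqref{eq:twobounds} gives $\tmix^{N,k}(1-\varepsilon)\le t_0\tau/2$ for some $\varepsilon>0$. This rules out cutoff.

Finally, let $\varphi$ be an eigenfunction of the generator with eigenvalue $\omega\ne0$, so that $\varphi$ is not constant. Running the chain for time $\tau$ multiplies $\max_{\xi,\xi'}|\varphi(\xi)-\varphi(\xi')|$ by a factor of at most $\bar d_N(1)$. Hence $|e^{\omega\tau}|\le\bar d_N(1)\le1-c$.
\end{proof}

\appendix

\section{Moderate deviations for stationary ASEP}\label{app}

We use the current estimate of Landon and Sosoe \cite[Section 2]{LS}, in unscaled coordinates. Let $G$ be the height function of a stationary ASEP on $\Z$ with $G(0,0)=0$, whose density lies in a compact subset of $(0,1)$. Let $\nu'$ be its characteristic speed. Then, uniformly in the density,
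\[
\P\big(|G(\nu't,t)-\E G(\nu't,t)|>ut^{1/3}\big)\le Ce^{-cu^{3/2}}\qquad\text{for }1\le u\le ct^{2/3}.
\]
The constants do not degenerate as $q\downarrow0$, so the case $q=0$ is included.

\begin{proof}[Proof of Lemma~\ref{lem:stat}]
The quantity $|G(\nu't,t)|$ is at most $t$ plus twice the number of rings at the origin. With the estimate above, this bounds every $L^p$ norm of the centered variable by $C_p(1+t^{1/3})$. Let $X(x,t)=G(x+\nu't,t)-\E G(x+\nu't,t)$. Spatial increments of $G$ are sums of independent variables, so stationarity gives
\[
\|X(x,t)-X(x',t')\|_p\le C_p\big(1+|x-x'|^{1/2}+|t-t'|^{1/3}\big).
\]
The oscillation of $X$ on a unit cell also has bounded moments.

Chain along the grids of mesh $4^j\times8^j$ in the box $|x|\le4^J$, $t\le8^J$. Level $j$ has $O(32^{J-j})$ links, each of norm at most $C_p2^j$. For $p\ge6$, the supremum of $|X|$ over the box therefore has $L^p$ norm at most
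\[
C_p\sum_{j\le J}32^{(J-j)/p}2^j\le C_p2^J .
\]

Now return to rescaled coordinates. A direct computation from \eqref{eq:scaling} shows that $G^\lambda(x,t)$ has mean $\lambda(x-z)+\lambda^2t/4$ and characteristic speed $-\lambda/2$. Let $Y(x,t)$ be the centered value of $G^\lambda(z+x-\lambda t/2,t)$. For $j\ge0$ and large $N$, the bound above becomes
\[
\Big\|\sup_{|x|\le2^j\delta^{2/3},\ t\le\delta}|Y(x,t)|\Big\|_p\le C_p2^{j/2}\delta^{1/3}.
\]
Apply Markov's inequality and sum over $j$. Except with probability $C_pu^{-p}$, we get $|Y(x,t)|\le u(\delta^{1/3}+\delta^{-1/3}|x|)$ for all $x$ and all $t\le\delta$. Taking $u=\delta^{-1/30}$ gives \eqref{eq:stat}, since $p$ is arbitrary.
\end{proof}

\end{document}
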